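\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{The breakdown point of community detection\\ near the Kesten--Stigum threshold}
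\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the sparse two-community block model with average degree $d$ and signal-to-noise ratio $1+\delta$, the communities can be detected even after an adversary changes a sufficiently small linear number of edges. We determine how small. Up to constant factors, the largest number of edge changes under which testing or weak recovery remains possible is $\delta^2\sqrt d\,n/\Lambda$. Here $\Lambda$ is explicit: it equals $\log(1/\delta)$ when $d\ge\log(1/\delta)$, and has order $\log^2(1/\delta)/d^{\log^*(1/\delta)}$ when $d$ is fixed. For corrupted vertices the answer is $\delta^2n/\Lambda$, up to constants when $d\ge\log(1/\delta)$ and up to one logarithm otherwise. Below these budgets, both tasks are solved in polynomial time. Above them, an adversary can turn the block model into an Erd\H{o}s--R\'enyi graph from which no estimator recovers the communities.
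\end{abstract}

\section{Introduction}

Let $d>1$. The nonbacktracking matrix of an Erd\H{o}s--R\'enyi (ER) graph with average degree $d$ satisfies, with high probability,
\[
|\lambda_2|=\sqrt d+o(1).
\]
The upper bound is a Ramanujan property \cite{BLM}, and the lower bound is an Alon--Boppana theorem \cite{McK}. In the stochastic block model (SBM), each vertex receives an independent uniform spin $\sigma_i=\pm1$, and each edge $ij$ is present independently with probability $d(1+\theta\sigma_i\sigma_j)/n$. We take $0<\theta<1$. The communities produce an eigenvalue near $d\theta$, which lies outside the ER bulk when
\[
\delta:=d\theta^2-1>0 .
\]
This is the Kesten--Stigum (KS) threshold. As predicted in \cite{DKMZ}, the spins can be estimated better than by chance exactly when $\delta>0$ \cite{MNS1,Mas,MNS2}. We study how much of the graph has to be altered before this ceases to be true.\\

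\noindent{\bf Robustness at the threshold.} A small clique is enough to mislead the nonbacktracking spectrum. Graph powering and the related distance matrix withstand perturbations of growing, but sublinear, size \cite{ABRS,AR,SM}. In this context Abbe and Ralli \cite{AR} pose the robust testing problem: for which model parameters, and for how many adversarially modified vertices, can the SBM still be told apart from ER?

Linear budgets are now known to be tolerable. Semidefinite programs are robust at large degree or large signal-to-noise ratio \cite{MS,MMV}. For every $\delta>0$, some positive fraction of the edges may be corrupted without preventing efficient testing \cite{BMR} or efficient weak recovery \cite{DdNS,MRW}. The same is true for a positive fraction of the vertices \cite{DdHS}. The accuracy that can be attained under corruption is studied in \cite{LM,DHLSS,HHMRS}. Monotone adversaries, which we do not consider, can shift the threshold \cite{MPW}.

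To our knowledge, the size of the tolerable fraction, or \emph{breakdown point}, has not been determined near the threshold, even up to a power of $\delta$. The evident attack adds noise until the model falls below the threshold. It changes about $\delta\sqrt d\,n$ edges, or about $\delta n$ vertices.\\

\noindent{\bf This paper.} We show that the breakdown point is quadratic in $\delta$, with a logarithmic correction $\Lambda$ that we identify. For edge corruptions it has order
\[
\delta^2\sqrt d\,n/\Lambda ,
\]
uniformly in the degree. The order is the same for testing and for weak recovery, and it is the same with or without a restriction to polynomial time. For vertex corruptions we obtain $\delta^2n/\Lambda$. In that case our bounds match up to constants when $d\ge\log(1/\delta)$, and differ by at most a factor $O(\log(1/\delta))$ at smaller degrees.\\

\noindent{\bf Where the scale comes from.} The following picture is only a guide to the proofs. The Bethe Hessian \cite{SKZ} is a symmetric counterpart of the nonbacktracking matrix, and its community eigenvalue is at distance about $\delta^2$ from the bulk. An adversary who wants to close this gap should work where the eigenvector is large. If the entries have mean square one, then a polynomially small fraction of them, in terms of $\delta$, have square at least of order $\Lambda$. The algorithm can afford to discard entries that are much larger, but it cannot discard these.

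The main difficulty is to show that an attack at this scale defeats every algorithm. We do so by duality. We show that no Lipschitz function of the graph changes quickly in expectation as $\theta$ decreases, because its discrete gradient converges to a kernel on pairs of trees that satisfies a family of commutation relations. This gives a coupling of the SBM with ER. Such a coupling might still leave a trace of the spins in the ER graph, and we remove that trace with the Borsuk--Ulam theorem.

\section{Results}
\subsection{Notations}

For $0\le u<1$, let $P_u$ be the law of the labelled graph $\bG=(G,\sigma)$ in the block model with parameters $(d,u)$. Under $P_0$ the graph is $ER(n,d/n)$. For graphs $G,G'$ on $[n]$, let $\dist_E(G,G')$ be the number of edges in their symmetric difference. Let $\dist_V(G,G')$ be the least number of vertices that cover these edges. Both are metrics.

\begin{definition}
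An \emph{edge adversary} with budget $\beta n$ sees $(G,\sigma)$ and outputs a possibly random graph $G'$ with $\dist_E(G,G')\le\beta n$. A \emph{vertex adversary} is defined in the same way with $\dist_V$. An algorithm knows $d$ and $\theta$, sees $G'$, and may use private randomness. It solves \emph{testing} if, against every adversary, it decides between $P_0$ and $P_\theta$ with error probability $o(1)$. It solves \emph{weak recovery} if, under $P_\theta$ and against every adversary, its output $\hat\sigma\in\{\pm1\}^n$ satisfies $\liminf_n\E\ip{\hat\sigma,\sigma}^2/n^2>0$. For either task, the \emph{breakdown points} $\beta_E$ and $\beta_V$ are the suprema of those $\beta$ for which the task is solvable.
\end{definition}

Put $L=\log(1/\delta)$, $z_0=L$ and $z_{\ell+1}=\log(1+z_\ell/d)$. Let $k\ge0$ be the first index with $z_k\le d$, and set
\begin{equation}\label{eq:Lambda}
\Lambda=\frac{L^2}{d^kz_k},\qquad \rho=\frac{\delta^2}{\Lambda}.
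\end{equation}
For small $\delta$ we have $L\le\Lambda\le2L^2$. If $d\ge L$, then $\Lambda=L$. If $d$ is fixed, then $k=\log^*(1/\delta)+O_d(1)$, where $\log^*$ is the iterated logarithm.

Throughout, $d_0>1$ is arbitrary, $d\ge d_0$ and $0<\delta\le\delta_0$. The positive constants $c$, $C$ and $\delta_0$ depend only on $d_0$. We take $\delta_0$ small enough that $\theta\le1-c$. The parameters $d$ and $\delta$ stay fixed as $n\to\infty$, and ``whp'' means with probability $1-o(1)$.

\subsection{The breakdown point}

\begin{theorem}\label{thm:main}
For testing and for weak recovery,
\[
c\rho\sqrt d\ \le\ \beta_E\ \le\ C\rho\sqrt d,
\qquad\qquad
\frac{c\rho}{1+L/d}\ \le\ \beta_V\ \le\ C\rho .
\]
The lower bounds are attained in polynomial time.
\end{theorem}

\begin{corollary}
If $d\ge\log(1/\delta)$, then
\[
\beta_E\asymp\frac{\delta^2\sqrt d}{\log(1/\delta)},\qquad \beta_V\asymp\frac{\delta^2}{\log(1/\delta)} .
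\]
If $d>1$ is fixed and $\delta\to0$, then
\[
\beta_E\asymp_d\frac{\delta^2\,d^{\log^*(1/\delta)}}{\log^2(1/\delta)},\qquad \beta_V=\delta^{2+o(1)} .
\]
\end{corollary}

\begin{remark}
The theorems of \cite{AR} let the adversary rewrite the subgraph induced on a set of vertices. With a set of size $\beta n$, this adversary is no stronger than our vertex adversary with budget $\beta n$, and no weaker than our edge adversary with budget $\beta n/2$. For fixed $d$, the critical size of the set is therefore $\delta^{2+o(1)}n$.
\end{remark}

Theorem \ref{thm:main} is the combination of Theorems \ref{thm:attack} and \ref{thm:alg} below.

\subsection{Erasing the communities}

We treat the two metrics together. Put $(\dist,\Gamma)=(\dist_E,1)$ in the edge case and $(\dist,\Gamma)=(\dist_V,d^{-1/2})$ in the vertex case. For $0<\ep\le1$, define a metric on labelled graphs by
\[
\dist_\ep(\bG,\bG')=\dist(G,G')+\ep\,|\{i:\sigma_i\ne\sigma_i'\}| .
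\]
The speed of the curve $u\mapsto P_u$ in the corresponding transport distance is
\[
s_\ep(u)=\limsup_{n\to\infty}\ \sup_f\ \frac1n\Big|\frac{\partial}{\partial u}\E_{P_u}f\Big| ,
\]
where $f$ ranges over the functions that are $1$-Lipschitz for $\dist_\ep$.

\begin{theorem}\label{thm:speed}
We have $s_\ep(u)\le d/2$. The limit $\lim_{\ep\to0}s_\ep(u)$ is zero for $0\le u\le d^{-1/2}$, and is at most $Cd\,\Gamma\delta/\Lambda$ for $d^{-1/2}<u\le\theta$.
\end{theorem}

The last interval has length at most $\delta/\sqrt d$. Integrating the speed therefore gives the budget in the next theorem.

\begin{theorem}\label{thm:attack}
Under $P_\theta$ there is an edge adversary with budget $C\rho\sqrt d\,n$, and a vertex adversary with budget $C\rho n$, whose output $G'$ has both of the following properties.
\begin{enumerate}
\item The law of $G'$ is within $o(1)$ of $ER(n,d/n)$ in total variation.
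\item $\sup_{\hat\sigma}\E\ip{\hat\sigma(G'),\sigma}^2=o(n^2)$, where the supremum is over all estimators.
\end{enumerate}
\end{theorem}

\subsection{A matching algorithm}

Let $t=d^{-1/2}(1+\delta)^{-1/4}$. Let $F$ be a graph on a subset of $[n]$, with adjacency matrix $A$ and degree matrix $D$, and let $J$ be the all-ones matrix. Define
\[
H(s)=I-sA+s^2(D-I),\qquad M_\pm(F)=H(\pm t)\pm t(1-t^2)\frac dnJ .
\]
We use the following semidefinite program and its dual:
\begin{equation}\label{eq:sdp}
\val(M)=\max\{-\ip{M,X}:X\succeq0,\ X_{ii}\le1\}
=\min\Big\{\sum_iy_i:y\ge0,\ M+\diag(y)\succeq0\Big\}.
\end{equation}
Against edge corruptions, the algorithm solves \eqref{eq:sdp} for $M_+(G')$. Against vertex corruptions, it also uses the dual variables to choose vertices to delete.

\begin{theorem}\label{thm:alg}
Testing and weak recovery can be solved in polynomial time against edge adversaries with budget $c\rho\sqrt d\,n$, and against vertex adversaries with budget $c\rho n/(1+L/d)$. In both cases $\liminf_n\E\ip{\hat\sigma,\sigma}^2/n^2\ge c\delta/\Lambda$.
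\end{theorem}

\begin{remark}
Several ingredients of the algorithm are known. Fan and Montanari \cite{FM} used the Bethe Hessian $H$, with a rank-one correction, as a dual certificate on ER graphs. Mohanty, Raghavendra and Wu \cite{MRW} used it for robust recovery, with test vectors built from the spins along nonbacktracking walks; see also \cite{DM,HHMRS}. Iterative filtering comes from robust statistics \cite{DKKLMS}, and our degree pruning follows \cite{DdHS}. What is needed here is an analysis that is sharp in both $\delta$ and $d$.
\end{remark}

\section{Open problems}

\begin{itemize}
\item We have not determined $\beta_V$ up to constants when $d\ll\log(1/\delta)$. Is it of order $\rho$ there as well?
\item What are the leading constants in Theorem \ref{thm:main}? Do they change when the algorithm must run in polynomial time?
\item The adversary in Theorem \ref{thm:attack} comes from duality and topology. Can it be made efficient?
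\item What is the breakdown point with more communities, in particular when the information-theoretic threshold lies below the KS threshold?
\end{itemize}

\section{Proofs}

Let $\PP_u$ be the law of the broadcast tree $T$. Its root has a uniform spin $\sigma$, every vertex has Poisson$(d)$ children, and each child agrees with its parent with probability $(1+u)/2$. A function of a rooted labelled graph is \emph{local} if it depends on a ball of fixed radius. Local functions of trees are extended by zero to balls that are not trees.

We use the following standard facts \cite{MNS1,BLM}. Under $P_u$, the balls around two independent uniform vertices $\bi,\bj$ converge in total variation to balls in independent copies $T,T'$ of the tree. Ball sizes have bounded moments of every order. Hence the empirical average of a local function bounded by a power of the ball size converges in probability to its expectation on $T$.

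\subsection{Proof of Theorem \ref{thm:speed}}

We first express the derivative as a quadratic form evaluated at a function $v$ on trees. We then show that a large class of operators nearly preserves the value of this form at $v$. Finally, we use these operators to replace $v$ by a function with small $L^1$ norm.

Fix $u$, $\ep$ and $1$-Lipschitz functions $f=f_n$, and pass to a subsequence that attains $s_\ep(u)$. Let $D_{ij}f=f(G+ij,\sigma)-f(G-ij,\sigma)$. Let $\nabla_if$ be $f(\bG)$ minus the value of $f$ after all edges at $i$ are deleted. Then $|D_{ij}f|\le1$, $|\nabla_if|\le\deg i$, and
\begin{equation}\label{eq:russo}
\frac1n\frac{\partial}{\partial u}\E f=\frac d{n^2}\sum_{i<j}\E[\sigma_i\sigma_jD_{ij}f].
\end{equation}
In particular $s_\ep(u)\le d/2$.

Write $T_j$ for the subtrees at the children of the root, and $T+T'$ for the tree obtained by attaching $T'$ as one more such subtree. Put $w=1+u\sigma\sigma'$, where $\sigma'$ is the root spin of $T'$. The Mecke formula for Poisson processes reads
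\begin{equation}\label{eq:mecke}
\E\sum_j\phi(T-T_j,T_j)=d\,\E[w\,\phi(T,T')].
\end{equation}
It shows that the law of $T+T'$ is absolutely continuous with respect to $\PP_u$. Let $\cF_R$ be generated by the shape of the tree and the spins at depth at least $R$. For a local function $\phi$ of one or two trees, $\phi_i$ is its value at $i$ in $\bG$, and $\phi_{ij}$ is its value at $(i,j)$ after the edge $ij$ is removed.

\begin{lemma}\label{lem:grad}
Along a further subsequence there are functions $g(T,T')$ and $h(T)$ such that
\[
\E[\phi_{\bi\bj}D_{\bi\bj}f]\to\E[g\phi],\qquad \E[\phi_\bi\nabla_\bi f]\to\E[h\phi]
\]
for all bounded local $\phi$. The kernel $g$ is symmetric, $|g|\le1$, and the following hold.
\begin{enumerate}
\item[(i)] $h(T+T')-h(T)=g(T,T')$ almost surely.
\item[(ii)] $\|g-\E[g\mid\cF_R\otimes\cF_R]\|_1\le C_{d,R}\,\ep$.
\item[(iii)] In the vertex case, $|h|\le1$ and $\|g\|_2\le C/\sqrt d$.
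\end{enumerate}
\end{lemma}

\begin{proof}
There are countably many types of balls. A diagonal argument and martingale convergence give $g$ and $h$, which inherit the pointwise bounds on $D_{ij}f$ and $\nabla_if$.

(i) We compute the limit of $\E[\nabla_\bi f\sum_{j\sim\bi}\phi_{\bi j}]$ in two ways. By \eqref{eq:mecke} it is $d\,\E[w\,h(T+T')\phi]$. On the other hand, adding the edge $ij$ increases $\nabla_if$ by $D_{ij}f$. The expectation therefore equals
\[
d\,\E\big[(1+u\sigma_\bi\sigma_\bj)(\nabla_\bi f+D_{\bi\bj}f)\phi_{\bi\bj}\big]+o(1).
\]
In the term containing $\nabla_\bi f$, average over $\bj$ using the law of large numbers. The limit is $d\,\E[w(h(T)+g)\phi]$.

(ii) Resample the spins at distance less than $R$ from $\{\bi,\bj\}$, given $G$ and all other spins. Their conditional law converges to the corresponding law on the trees. Indeed, the non-edges at a vertex $i$ contribute a factor $\exp(-d-du\sigma_i\sum_j\sigma_j/n+o(1))$, which is $e^{-d}+o(1)$ whp. The resampling changes $D_{\bi\bj}f$ by at most $2\ep$ times the number of resampled spins. Hence $|\E[g(\phi-\E[\phi\mid\cF_R\otimes\cF_R])]|\le C_{d,R}\,\ep\|\phi\|_\infty$, which gives (ii).

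(iii) Condition on the spins, and write $p_e$ for the edge probabilities. Expand in the orthonormal basis $\prod_{e\in S}(A_e-p_e)/\sqrt{p_e(1-p_e)}$, indexed by edge sets $S$. As a function of the edges at one vertex, $f$ has variance at most $1/4$. Summing over the vertices gives
\begin{equation}\label{eq:vinf}
\sum_S|V(S)|\,\hat f(S)^2\le n/4 .
\end{equation}
Let $\phi$ be symmetric, bounded and local. Call $S$ dense if it has more edges than it has vertices outside $\{i,j\}$. We claim that $\phi_{ij}$ has Fourier mass $o(1)$ on dense sets. Only edges that touch the two balls affect $\phi_{ij}$, so $\sum_S|S|\hat\phi_{ij}(S)^2=O(1)$. It thus suffices to consider sets of a fixed size $e$. Each has $\hat\phi_{ij}(S)^2=O(n^{-e})$, and $O(n^{e-1})$ of them are dense. This proves the claim.

Now
\[
\sum_{i<j}p_{ij}\E[\phi_{ij}D_{ij}f]=\sum_{i<j}\sqrt{\frac{p_{ij}}{1-p_{ij}}}\sum_{S\not\ni ij}\hat f(S+ij)\,\hat\phi_{ij}(S).
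\]
Dense sets contribute $o(n)$, because $|D_{ij}f|\le1$. Every other set satisfies $|S+ij|\le|V(S+ij)|$. By Cauchy--Schwarz and \eqref{eq:vinf}, the sum is at most $(\frac n4\sum_{i<j}p_{ij}\E\phi_{ij}^2)^{1/2}+o(n)$. In the limit, $\E[wg\phi]\le(\E[w\phi^2]/2d)^{1/2}$. Hence $\E[wg^2]\le1/(2d)$, and $w\ge c$.
\end{proof}

By \eqref{eq:russo}, $s_\ep(u)=\frac d2|\E[g\sigma\sigma']|$. In both cases $\|g\|_2\le C\Gamma$. Define
\[
m=\lim_{R\to\infty}\E[\sigma\mid\cF_R],\qquad q=\E m^2,\qquad v=m-q\sigma,
\]
and
\[
\cH=\{b\in L^2(\PP_u):\E[b\mid\sigma]=0\},\qquad Ub=d^{-1/2}\sum_jb(T_j).
\]
By symmetry $\E[m\mid\sigma]=q\sigma$ and $\E[m^2\mid\sigma]=q$. Thus $v\in\cH$ and $\E[v^2\mid\sigma]\le q$. The first assertion of the next lemma is a known information-percolation bound; compare \cite{EKPS,AB}.

\begin{lemma}\label{lem:m}
We have $q\le2\max(du^2-1,0)$. Moreover $\|v-Uv\|_2\le Cq$ and $\E m^4\le Cq^2$.
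\end{lemma}

\begin{proof}
Consider two conditionally independent symmetric observations of $\sigma$, with posterior means $X$ and $Y$. Their joint law has density $1+XY$ with respect to the product of the marginals, and the combined posterior mean is $(X+Y)/(1+XY)$. The mean posterior variance is therefore
\[
\E_{\otimes}\frac{(1-X^2)(1-Y^2)}{1+XY}\ \ge\ \E(1-X^2)\,\E(1-Y^2),
\]
by symmetry and $1/(1+z)\ge1-z$. Apply this to the subtrees $T_j$, observed at depth $R$, and let $R\to\infty$. With $\lambda=u\sqrt d$ we get $1-q\ge\E(1-u^2q)^{\deg}=e^{-\lambda^2q}$. So $q+q^2/2\le\lambda^2q$, which proves the first assertion.

We may now assume $\lambda>1$. Let $Y=d^{-1/2}\sum_jm(T_j)$. It is measurable for every $\cF_R$, so $\E[mY]=\E[\sigma Y]=\lambda q$. Also $\E Y^2=q+\lambda^2q^2$. Hence $\|m-Y\|_2\le\lambda q$. Since $\|m-v\|_2=q$ and $\|Y-Uv\|_2=q\sqrt{1+\lambda^2}$, the second assertion follows.

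Given $\sigma$, the variable $Y$ is compound Poisson, with mean $\lambda q\sigma$, variance $q$ and fourth cumulant $\E m^4/d$. Thus $\|Y\|_4\le d^{-1/4}\|m\|_4+C\sqrt q$. If $\bar Y$ is $Y$ clipped to $[-1,1]$, then $\E(m-\bar Y)^4\le4\lambda^2q^2$. Therefore $(1-d^{-1/4})\|m\|_4\le C\sqrt q$.
\end{proof}

Define a self-adjoint operator $\cK$ on $\cH$ by
\[
\ip{a,\cK b}=\E[w\,g(T,T')\,a(T)b(T')].
\]
Its norm is at most $C\Gamma$. With primes denoting evaluation at $T'$,
\[
\ip{v,\cK v}=\E[gvv']+u\,\E[g(\sigma m-q)(\sigma'm'-q)].
\]
By Lemma \ref{lem:grad}(ii), we may replace $\sigma,\sigma'$ by $m,m'$ in the last term and in $\E[g\sigma\sigma']$. The error is $o_\ep(1)$, meaning that it tends to zero with $\ep$ for fixed $d$ and $u$, uniformly in $f$. If $du^2\le1$ then $m=0$, and the theorem follows. Otherwise Lemma \ref{lem:m} gives $q\le2\delta$ and
\[
|\E[g\sigma\sigma']-\ip{v,\cK v}|\le\|g\|_2\,(2q^{3/2}+\E m^4)+o_\ep(1)\le C\Gamma\delta^{3/2}+o_\ep(1).
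\]
It remains to prove
\begin{equation}\label{eq:goal}
|\ip{v,\cK v}|\le C\Gamma\delta/\Lambda .
\end{equation}
The bound on $\|\cK\|$ already gives $C\Gamma\delta$. The factor $\Lambda$ comes from Lemma \ref{lem:grad}(i).

For $\varphi\in L^2(\PP_u)$ with $\E[\varphi\mid\sigma]=1$, let
\[
U_\varphi b=d^{-1/2}\sum_j\varphi(T-T_j)\,b(T_j).
\]
We call $U_\varphi$ a \emph{shift} if it is bounded on $\cH$. Note that $U=U_1$.

\begin{lemma}\label{lem:shift}
Let $V_1,\dots,V_r$ be shifts, let $\Pi=\prod_i\|V_i\|$, and let $v_i=V_i\cdots V_1v$. For $0\le i,j\le r$,
\[
|\ip{v_i,\cK v_j}-\ip{v,\cK v}|\le Cr\,\Pi^2\,\Gamma\delta^{5/4}.
\]
\end{lemma}

\begin{proof}
For $b\in\cH$ we have $\E[wb(T')\mid T]=0$. So \eqref{eq:mecke} gives
\begin{equation}\label{eq:ibp}
\E[F\cdot U_\varphi b]=\sqrt d\;\E\big[w\,(F(T+T')-F(T))\,\varphi(T)\,b(T')\big]
\end{equation}
for bounded $F$, and also for $F=Ua$ with $a\in\cH$. Taking $F$ to be a function of $\sigma$ shows that shifts map $\cH$ to itself. Taking $F=Ua$ shows that $U_\varphi^*U=I$. In particular $U$ is an isometry, and every shift has norm at least $1$.

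Next take a third independent tree $T''$, put $w''=1+u\sigma\sigma''$, and apply \eqref{eq:ibp} with $F=w''g(\cdot,T'')$. By Lemma \ref{lem:grad}(i),
\[
\ip{U_\varphi b,\cK a}=\sqrt d\;\E\big[ww''\varphi(T)b(T')a(T'')\big(h(T+T'+T'')-h(T+T')-h(T+T'')+h(T)\big)\big].
\]
This is symmetric in $a$ and $b$. Hence $\cK U_\varphi=U_\varphi^*\cK$ for every shift.

Let $\psi=\cK v$. Then $U^*\psi=\cK Uv$, so
\[
\|\psi-U\psi\|_2^2=2\ip{\psi,\psi-U^*\psi}=2\ip{\cK v,\cK(v-Uv)}\le C\Gamma^2\delta^{3/2}.
\]
The two relations give $\cK v_j-\psi=V_j^*(\cK v_{j-1}-U\psi)$. By induction, $\|\cK v_j-\psi\|_2\le Cr\Pi\Gamma\delta^{3/4}$. Finally,
\[
\ip{v_i,\cK v_j}-\ip{v,\cK v}=\ip{v_i,\cK v_j-\psi}+\ip{\cK v_i-\psi,v},
\]
and $\|v_i\|_2\le\Pi\sqrt{2\delta}$.
\end{proof}

We will choose the shifts so that a large multiple of $v_r$ is a difference of two probability densities.

\begin{definition}
A \emph{pair of level $y$} consists of functions $\omega$ and $b\in\cH$ such that, for every $s\in[0,1]$, the function $\omega_s=\omega+sb$ satisfies
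\[
\omega_s\ge0,\qquad \E[\omega_s\mid\sigma]=1,\qquad \E[\omega_s^2\mid\sigma]\le e^y .
\]
Let $p_N=e^{-d}d^N/N!$. A \emph{free step} and a \emph{step of degree $N\ge1$} are given by
\begin{align*}
\text{free:}&\quad \Phi(s)=\prod_j\omega_s(T_j), && \bar N=d, && y'=d(e^y-1);\\
\text{degree }N:&\quad \Phi(s)=\frac{\one[\deg=N]}{p_N}\prod_j\omega_s(T_j), && \bar N=N, && y'=Ny+d+N\log(1+N/d).
\end{align*}
The step replaces $(\omega,b)$ by $(\Phi(0),\Phi(1)-\Phi(0))$.
\end{definition}

\begin{lemma}\label{lem:step}
A step produces a pair of level $y'$. Moreover $\Phi'(s)=\bar Nd^{-1/2}U_{\varphi_s}b$ for a shift with $\|U_{\varphi_s}\|\le e^{y'}$.
\end{lemma}

\begin{proof}
Condition on the root spin. The $T_j$ are then independent, and $\varrho:=\E\,\omega_s(T_j)^2\in[1,e^y]$. Clearly $\Phi(s)\ge0$ and $\E\Phi(s)=1$. Its second moment is $e^{d(\varrho-1)}$ or $\varrho^N/p_N$, and both are at most $e^{y'}$. By convexity the new pair has level $y'$.

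The formula for $\Phi'$ holds with $\varphi_s=\prod_j\omega_s(T_j)$ in a free step. In a step of degree $N$ it holds with this product multiplied by $\one[\deg=N-1]/p_{N-1}$. Let $a\in\cH$ and $\alpha=\E\,a(T_j)^2$. Since $a(T_j)$ is centered, $(\E\,a(T_j)\omega_s(T_j))^2\le\alpha(\varrho-1)$. Given that the root has $N$ children,
\[
\E\Big(\sum_ja(T_j)\prod_{l\ne j}\omega_s(T_l)\Big)^2\le\alpha\big(N\varrho^{N-1}+N(N-1)(\varrho-1)\varrho^{N-2}\big).
\]
Average over the degree and the root spin. In a free step this gives $\|U_{\varphi_s}\|^2\le(1+y')e^{y'}$. In a step of degree $N$ it gives $\|U_{\varphi_s}\|^2\le de^{Ny}/p_N\le de^{y'}$. Both bounds are at most $e^{2y'}$.
\end{proof}

Start from a pair $(1,\kappa_0v)$ and perform $r$ steps, reaching levels $y_1,\dots,y_r$. An average of shifts is a shift. So after $i$ steps $b=\kappa_iv_i$, where $v_i$ is as in Lemma \ref{lem:shift}, $\|V_i\|\le e^{y_i}$, and each step multiplies $\kappa_i$ by $\bar N/\sqrt d$.

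\begin{lemma}\label{lem:schedule}
One can choose $\kappa_0$ and $1\le r\le CL$ steps, each free or of degree at least $2$, so that $\sum_iy_i\le L/20$ and $\kappa_r^2\ge c\Lambda/\delta$.
\end{lemma}

\begin{proof}
If $0\le x_0\le d$ and $x_{i+1}=\log(1+x_i/d)$, then
\begin{equation}\label{eq:iter}
cx_0\le d^ix_i\le x_0\qquad\text{for all }i .
\end{equation}
The upper bound is immediate, and it implies $dx_{i+1}\ge x_i(1-d^{-i}/2)$, which gives the lower bound.

Let $\log2\le Y\le\min(d,L)$. Put $x_0=Y$, and let $r'$ be least with $Yd^{-r'}\le\delta/2$. Take $\kappa_0^2=x_{r'}/(2\delta)\le1/4$. Since $|v|\le2$ and $q\le2\delta$, the pair $(1,\kappa_0v)$ has level $x_{r'}$. After $r'\le CL$ free steps we reach level $Y$, with
\begin{equation}\label{eq:free}
\kappa_{r'}^2\ge cY/\delta,\qquad \sum_{i\le r'}y_i\le CY .
\end{equation}

Let $\gamma\in(0,1)$ be a small constant. If $d\ge\gamma L$, then $\Lambda\le2L/\gamma$, and we stop here with $Y=\gamma L$.

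Suppose that $d<\gamma L$. Then $k\ge1$, and $z_\ell>\log2$ for $\ell\le k$. Take $Y=z_k$, and continue with steps of degrees $N_{k-1},\dots,N_0$, in this order. Writing $Q_\ell=z_kN_{k-1}\cdots N_\ell$ and $Q_k=z_k$, we choose
\[
N_\ell=\lceil2z_\ell/z_{\ell+1}\rceil\quad(1\le\ell<k),\qquad N_0=\lceil\gamma L/Q_1\rceil .
\]
For $\ell\ge1$ we have $2^{k-\ell}z_\ell\le Q_\ell\le3^{k-\ell}z_\ell$. Since $z_{\ell+1}\le\log(1+z_\ell)$, we have $k\le\log^*L+C$, and so $Q_1\le\sqrt L$ when $\delta_0$ is small. Therefore $N_0\ge2$ and $\gamma L\le Q_0\le2\gamma L$. By \eqref{eq:free},
\[
\kappa_r^2\ge\frac{cz_k}{\delta}\cdot\frac{(Q_0/z_k)^2}{d^k}\ge\frac{c\gamma^2\Lambda}{\delta}.
\]

Let $Y_\ell$ be the level after the step of degree $N_\ell$, and let $Y_k=z_k$. For every $\ell<k$ we have $N_\ell\le5z_\ell$, and hence $\log(1+N_\ell/d)\le5z_{\ell+1}$. For $\ell\ge1$ we also have $d\le N_\ell\le2N_\ell z_{\ell+1}$, while $d\le Q_0$. It follows that
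\[
\frac{Y_\ell}{Q_\ell}\le\frac{Y_{\ell+1}}{Q_{\ell+1}}+\frac{7z_{\ell+1}}{Q_{\ell+1}}+\one[\ell=0].
\]
Summing the geometric series gives $Y_\ell\le16Q_\ell$. As $Q_\ell\ge2Q_{\ell+1}$, we get $\sum_\ell Y_\ell\le64\gamma L$.

In both cases the sum of all levels is at most $C\gamma L$, with $C$ independent of $\gamma$. Choose $\gamma$ so that this is at most $L/20$.
\end{proof}

With this choice $\Pi\le\delta^{-1/20}$. The error in Lemma \ref{lem:shift} is then at most $CL\Gamma\delta^{23/20}\le C\Gamma\delta/\Lambda$.

In the edge case, $\kappa_rv_r$ is a difference of two probability densities and $|wg|\le2$. Hence
\[
|\ip{v_r,\cK v_r}|\le8/\kappa_r^2\le C\delta/\Lambda ,
\]
and \eqref{eq:goal} follows.

In the vertex case, let $\Phi$ belong to the last step, and let $b=\kappa_{r-1}v_{r-1}$. The function
\[
\Theta=\Phi(1)-2\Phi(\tfrac12)+\Phi(0)=\int_0^1\min(s,1-s)\,\Phi''(s)\,ds
\]
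has $\|\Theta\|_1\le4$, so $|\E[h\Theta]|\le4$. The derivative $\Phi''(s)$ is a sum over ordered pairs of distinct children. Apply \eqref{eq:mecke} to the first child, as in \eqref{eq:ibp}, and use Lemma \ref{lem:grad}(i). This gives
\[
\E[h\,\Phi''(s)]=N_*\,d^{-1/2}\ip{U_{\tilde\varphi_s}b,\cK b}.
\]
For a free step, $N_*=d^2$ and $\tilde\varphi_s=\varphi_s$. For a step of degree $N$, $N_*=N(N-1)$ and $\tilde\varphi_s$ is the function of Lemma \ref{lem:step} for degree $N-1$. In either case $N_*\ge\bar N^2/2$, and $\tilde V=4\int_0^1\min(s,1-s)U_{\tilde\varphi_s}\,ds$ is a shift of norm at most $e^{y_r}$. Consequently
\[
|\ip{\tilde Vv_{r-1},\cK v_{r-1}}|\le\frac{32}{\sqrt d\,\kappa_r^2}\le C\Gamma\delta/\Lambda .
\]
Lemma \ref{lem:shift}, with $\tilde V$ in place of $V_r$, gives \eqref{eq:goal}. This proves Theorem \ref{thm:speed}. \qed

\subsection{Proof of Theorem \ref{thm:attack}}

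By Theorem \ref{thm:speed} and dominated convergence, we can fix $\ep>0$ so that
\begin{equation}\label{eq:length}
\int_0^\theta s_\ep(u)\,du\le C\Gamma\sqrt d\,\rho .
\end{equation}
Call a sequence of couplings of $P_u$ and $P_{u'}$ \emph{short} if whp $\dist_\ep(\bG,\bG')\le n|\int_u^{u'}s_\ep|+o(n)$.

\begin{lemma}\label{lem:couple}
Short couplings exist for all $u,u'\in[0,\theta]$.
\end{lemma}

\begin{proof}
Generate $\bG$ from the spins and one independent uniform variable for each pair. The Efron--Stein inequality shows that every $1$-Lipschitz function has variance $O(n)$. Fix $\eta>0$, and let $\mathcal A$ be any set with $P_u(\mathcal A)\ge\eta$. Then $f=\dist_\ep(\cdot,\mathcal A)$ has $\E_{P_u}f=O(\sqrt n)$. By the reverse Fatou lemma, $\E_{P_{u'}}f\le n|\int_u^{u'}s_\ep|+o(n)$. By Chebyshev's inequality the same bound holds for $f$ itself whp, uniformly in $\mathcal A$.

Strassen's theorem \cite{Str} gives a coupling with $\PP(\dist_\ep>r)\le\eta$ whenever $P_u(\mathcal A)\le P_{u'}(\dist_\ep(\cdot,\mathcal A)\le r)+\eta$ for all $\mathcal A$. Apply it, and let $\eta\to0$ slowly.
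\end{proof}

Taking $(u,u')=(\theta,0)$ already rules out testing. For recovery we need couplings whose local statistics vary continuously. A short coupling \emph{realizes} a coupling $\mu$ of $\PP_u$ and $\PP_{u'}$ if the empirical law of the rooted pairs $((\bG,i),(\bG',i))$, $i\in[n]$, converges locally in probability to $\mu$.

\begin{lemma}\label{lem:family}
Every subsequence of $n$ has a further subsequence along which the following holds. There is a continuous family $(\mu_{u,u'})_{u,u'\in[0,\theta]}$ of realizable couplings such that each $\mu_{u,u}$ is the diagonal coupling.
\end{lemma}

\begin{proof}
Suppose that $\dist_\ep(\bG,\bG')\le\eta n$. All differences between the two labelled graphs are covered by $\eta n/\ep$ vertices. Suppose also that the squared sizes of the radius-$R$ balls sum to $O(n)$ in both graphs, as they do whp. By Cauchy--Schwarz, only $O(\sqrt\eta\,n)$ of these balls differ.

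Take a grid in $[0,\theta]$ whose mesh tends to zero sufficiently slowly. Glue short couplings of consecutive grid points into a piecewise constant process $(\bG_u)$. Whp the distance bound holds for all pairs $u,u'$ at once. Since $s_\ep\le d/2$, the previous paragraph shows that the empirical laws of $(\bG_u,\bG_{u'})$ are asymptotically equicontinuous in $(u,u')$. Along a subsequence they converge in distribution to a random continuous family of couplings of the tree laws, diagonal when $u=u'$. Fix a family $(\mu_{u,u'})$ in the support of this limit.

Given $u,u'$, condition on the event that the above high-probability bounds hold and that the empirical law lies in a neighborhood of $\mu_{u,u'}$. If the neighborhood shrinks slowly enough, this event has probability at least $n^{-1/2}$. By the variance bound, conditioning changes the mean of a $1$-Lipschitz function of either graph by $O(n^{3/4})$. Rounding $u$ and $u'$ to the grid changes it by $o(n)$. By Kantorovich duality, the two conditioned marginals can be coupled to $P_u$ and $P_{u'}$ at expected distance $o(n)$. Gluing these couplings realizes $\mu_{u,u'}$.
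\end{proof}

Write $\mu^+=\mu$, and let $\mu^-$ be obtained by reversing all spins in both trees. It is also realizable. After a common random relabelling, all realizations are invariant under permutations of $[n]$.

We now track the original spins while the labelled graph is being changed. Let $z\in[-1,1]^n$ be coupled to $\bG\sim P_u$, with a permutation-invariant joint law. We say that $z$ has \emph{profile} $\pi$ in $\bG$ if
\[
\frac1n\sum_iz_i\,a(\bG,i)\to\pi(a)\quad\text{in probability, for every bounded local }a.
\]
Then $\pi$ is a signed measure with $|\pi|\le\PP_u$. Let $\pi_R$ be its density with respect to $\PP_u$ on balls of radius $R$, so that $|\pi_R|\le1$.

\emph{Noise at rate $\nu$} resamples each potential edge with probability $\nu$, independently, from its law given the spins. It preserves $P_u$ and whp changes at most $2\nu dn$ edges. Locally, it deletes branches and attaches independent new ones. A second moment calculation therefore shows that it sends the profile $\pi$ to $a\mapsto\pi(\mathcal Q_ua)$. Here $\mathcal Q_ua$ is the expectation of $a$ after this operation on the tree. It is bounded, local and continuous in $u$.

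The next lemma says that after noise only the profile is visible. Its proof uses the familiar fact that symmetric polynomials of low degree are functions of subgraph counts.

\begin{lemma}\label{lem:noise}
Let $\bG'$ be obtained from $\bG$ by noise at rate $\nu$, and let $\pi'$ be the profile of $z$ in $\bG'$. If $z'\in[-1,1]^n$ is generated from $\bG'$ and independent randomness, then
\[
\limsup_n\ \E\Big(\frac1n\sum_i\big(z_i-\pi'_R(\bG',i)\big)z_i'\Big)^2\le3(1-\nu)^R .
\]
For $u=0$ the same holds with the spins omitted from $\bG$, $\bG'$ and the profile.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be generated by the isomorphism type of $\bG'$ and the type of the radius-$R$ neighborhood of the ordered pair $(\bi,\bj)$. By reversibility, $\E[z_iz_j\mid\bG']$ is the noise operator applied to a function bounded by $1$. Given the spins, it is therefore within $(1-\nu)^R$ in $L^2$ of its Fourier truncation at degree $R$.

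This truncation is invariant under simultaneous relabelling of the graph and of $(i,j)$. So it is a linear combination of counts of spin-labelled subgraphs with at most $R$ edges, rooted at $(i,j)$, whose coefficients depend only on $n$ and the number of plus spins. By inclusion--exclusion we can replace these by homomorphism counts, which factor over components. The components containing a root are determined by the radius-$R$ neighborhood, and the others by the type of $\bG'$. The truncation is thus $\mathcal G$-measurable. The same argument applies to $\E[z_i\mid\bG']$.

Put $\tilde z_i=z_i-\pi'_R(\bG',i)$. It follows that $\E[\tilde z_\bi\tilde z_\bj\mid\bG',\bi,\bj]$ is within $3(1-\nu)^R$ in $L^2$ of $\E[\tilde z_\bi\tilde z_\bj\mid\mathcal G]$. Whp the balls around $\bi$ and $\bj$ are disjoint and nonadjacent. The latter conditional expectation therefore has $L^1$ norm at most
\[
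\E\Big(\sum_\tau\Big|\frac1n\sum_i\tilde z_i\,\one[\text{the radius-$R$ ball at $i$ has type }\tau]\Big|\Big)^2+o(1).
\]
This tends to zero, by the definition of $\pi'_R$ and tightness of the ball types. Finally, the expectation in the lemma equals $\E\big[z'_\bi z'_\bj\,\E[\tilde z_\bi\tilde z_\bj\mid\bG',\bi,\bj]\big]$. When $u=0$ the noise does not use the spins, so the proof also applies without them.
\end{proof}

Suppose that we apply noise, and then draw $\bG''$ given $\bG'$ from a realization of $\mu$. Use the lemma with $z'_i=a(\bG'',i)$, where $a$ is local and $|a|\le1$. It shows that $z$ has a profile in $\bG''$, namely
\begin{equation}\label{eq:transfer}
\pi''(a)=\lim_{R\to\infty}\int\pi'_R(T)\,a(T')\,d\mu(T,T'),
\end{equation}
and that the error at radius $R$ is at most $2(1-\nu)^{R/2}$. For each $R$ the integral is continuous in $(u,\pi,\mu)$, for convergence on bounded local functions. Since the error bound is uniform, $\pi''$ is also continuous in $(u,\pi,\mu)$.

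We now build the adversary, by an argument modelled on the Hobby--Rice theorem \cite{HR}. Fix $\eta>0$, let $\nu=\rho/d$, and choose $R$ with $2(1-\nu)^{R/2}\le\eta$. Choose types $\tau_1,\dots,\tau_N$ of radius-$R$ balls \emph{without spins} whose total probability in the tree is at least $1-\eta$. For a point $x=(x_0,\dots,x_N)$ of the unit sphere $S^N$, put $u_0=\theta$ and $u_{j+1}=u_j-\theta x_j^2$, so that $u_{N+1}=0$. Starting from $(G,\sigma)\sim P_\theta$, do the following.
\begin{enumerate}
\item For $j=0,\dots,N$, apply noise at rate $\nu/(N+1)$, and then a realization of $\mu^{\operatorname{sgn}x_j}_{u_j,u_{j+1}}$.
\item Apply noise at rate $\nu$, and output the graph $G'$.
\end{enumerate}
The output has law $ER(n,d/n)$. By \eqref{eq:length}, whp
\[
\dist(G,G')\le(C\Gamma\sqrt d\,\rho+4\rho+o(1))\,n .
\]

Let $\pi^x$ be the final profile of the original spin vector $z=\sigma$. When $x_j=0$ both signs give the diagonal coupling. So by \eqref{eq:transfer}, $\pi^x$ is well defined and continuous on $S^N$. Replacing $x$ by $-x$ conjugates every step by spin reversal, and the initial profile is odd under spin reversal. Hence the continuous map
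\[
x\longmapsto\big(\pi^x(\tau_1),\dots,\pi^x(\tau_N)\big)\in\mathbb R^N
\]
is odd. By the Borsuk--Ulam theorem it vanishes at some $x$.

For this $x$, the radius-$R$ density of the profile without spins has $L^1$ norm at most $\eta$. Apply the last assertion of Lemma \ref{lem:noise} to the final noise, with $z'=\hat\sigma(G')$. For every sequence of estimators,
\[
\limsup_n\E\ip{\hat\sigma(G'),\sigma}^2/n^2\le4\eta^2 .
\]
On the event of probability $o(1)$ that the budget would be exceeded, the adversary leaves $G$ unchanged. The budget does not depend on $\eta$, and the construction is available along a subsequence of every subsequence. For each $\eta$, such an adversary therefore exists for all large $n$, with $5\eta^2$ in place of $4\eta^2$ and total variation error at most $\eta$. Letting $\eta\to0$ slowly proves Theorem \ref{thm:attack}. \qed

\subsection{Proof of Theorem \ref{thm:alg}}

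Put
\[
\alpha=(1-t^2)(td\theta-1),\qquad K=2d+24L,\qquad \Xi=1+L/d .
\]
Then $c\delta\le\alpha\le\delta$ and $t^2d=(1+\delta)^{-1/2}$. By a Chernoff bound, a Poisson$(d)$ variable exceeds $K$ with probability at most $\delta^{24}$. So under either hypothesis, whp,
\begin{equation}\label{eq:degrees}
|\{i:\deg i>K\}|\le\delta^3n,\qquad \sum_{i:\deg i>K}\deg i\le\delta^3dn .
\end{equation}

We use Theorems 3 and 4 of \cite{BLM}. They state that whp all nonbacktracking eigenvalues have modulus at most $\sqrt d+o(1)$, apart from one eigenvalue $d+o(1)$ and, under $P_\theta$, one eigenvalue $d\theta+o(1)$.

\begin{lemma}\label{lem:spec}
Under $P_0$, whp $M_\pm(G)\succeq-o(1)I$. Under $P_\theta$, whp $M_-(G)\succeq-o(1)I$ and
\[
M_+(G)\succeq-\alpha\,\sigma\sigma^\top/n-o(1)I .
\]
\end{lemma}

\begin{proof}
Let $u\in\{0,\theta\}$ and $s=\pm t$. Let $(\xi,\mu_\xi)$ be either $(\one,d)$ or $(\sigma,du)$. Let $A_\ell$ count the nonbacktracking walks of length $\ell$, with $A_{-1}=0$. Define
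\[
\Delta_\ell=(A_\ell-\mu_\xi A_{\ell-1})\xi,\qquad x^\xi=\sum_{\ell=0}^Rs^\ell\Delta_\ell,\qquad \kappa_\xi=(1-s^2)(1-s\mu_\xi).
\]
The recursions $A_2=A^2-D$ and $A_{\ell+1}=AA_\ell-(D-I)A_{\ell-1}$, for $\ell\ge2$, give
\[
H(s)x^\xi=\kappa_\xi\xi-s^{R+1}\Delta_{R+1}+s^{R+2}(D-I)\Delta_R\qquad(R\ge3).
\]
On the tree, let $N_\ell$ be the size of generation $\ell$. For $\ell\ge1$, the values of $\Delta_\ell$ at the root are martingale differences with conditional variances $dN_{\ell-1}$. The last two terms above therefore have mean square $O_d((t^2d)^R)$. If $R\to\infty$ slowly enough, then whp $\|x^\xi\|=O(\sqrt n)$ and
\begin{equation}\label{eq:approx}
\|H(s)x^\xi-\kappa_\xi\xi\|=o(\sqrt n),\qquad \ip{x^\xi,\xi'}=n\one[\xi=\xi']+o(n).
\end{equation}

By the Ihara--Bass formula \cite{Bass}, the zeros of $\det H$ in the open unit disc are reciprocals of nonbacktracking eigenvalues, with the same multiplicities. Since $H(0)=I$, the number of negative eigenvalues of $H(s)$ is at most the number of zeros between $0$ and $s$. By the quoted theorems, this is at most the number of negative $\kappa_\xi$.

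Let $Y$ have columns $x^\one$ and $x^\sigma$. By \eqref{eq:approx}, $Y^\top H(s)Y/n\to\diag(\kappa_\one,\kappa_\sigma)$, which is invertible. The span of $Y$ thus accounts for all negative directions, and $H=H(s)$ is positive semidefinite on its $H$-orthogonal complement. Equivalently,
\[
H\succeq HY(Y^\top HY)^{-1}Y^\top H=\big(\kappa_\one J+\kappa_\sigma\sigma\sigma^\top\big)/n+o(1),
\]
with the error in operator norm. Now add $s(1-s^2)dJ/n$. The coefficient of $J/n$ becomes $1-s^2>0$. Also $\kappa_\sigma>0$, except that $\kappa_\sigma=-\alpha$ when $(u,s)=(\theta,t)$.
\end{proof}

\begin{lemma}\label{lem:vector}
There is $c_1=c_1(d_0)>0$ for which the following holds whp under $P_\theta$. For every $Z_1\subseteq[n]$ with $|Z_1|\le c_1\rho n/\Xi$, some $v\in[-1,1]^n$ vanishes on $Z_1$ and satisfies $v^\top M_+(G)v\le-c_1\rho n$.
\end{lemma}

\begin{proof}
Take $x=x^\sigma$ with $s=t$. We first bound its value at the root of the tree, uniformly in $R$. The recursion for $z_\ell$ gives $\E e^{z_\ell N_\ell}=e^L$. Put $W_\ell=N_\ell/d^\ell$. By \eqref{eq:iter} and the monotonicity of $d^\ell z_\ell$,
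\[
\E e^{\zeta W_\ell}\le e^L\quad\text{for all }\ell,\qquad\text{where }\zeta=cd^kz_k=cL^2/\Lambda\le L .
\]
The martingale $x-\sigma$ has total conditional variance $V=\sum_{\ell=1}^R(t^2d)^\ell W_{\ell-1}$, and the weights sum to at most $3/\delta$. By Jensen's and Markov's inequalities, $\PP(V>V_0)\le\delta^{24}$ for $V_0=75L/(\zeta\delta)$.

Given the previous generations, $\Delta_\ell$ is a centered compound Poisson variable with jumps $\pm1$. So for $|\lambda|\le1$, the conditional mean of $e^{\lambda\Delta_\ell}$ is at most $e^{\lambda^2dN_{\ell-1}}$. It follows that $\E e^{\lambda(x-\sigma)-\lambda^2V}\le1$. The choice $\lambda=\pm\sqrt{24L/V_0}$ is allowed and gives
\[
\PP(|x|>\tau)\le3\delta^{24},\qquad\text{where }\tau^2=C\Lambda/\delta .
\]
Also $\E\Delta_\ell^4=\E[dN_{\ell-1}+3d^2N_{\ell-1}^2]\le Cd^{2\ell}$, so $\|x\|_4\le C/\delta$.

In the graph, let $Z_0=\{i:|x_i|>\tau\text{ or }\deg i>K\}$. By H\"older's inequality with exponents $4,2,4$ and the law of large numbers, whp
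\[
|Z_0|\le\delta^3n,\qquad \sum_{i\in Z_0}(1+t^2\deg i)x_i^2\le\delta^3n .
\]
By \eqref{eq:approx}, $\|M_+x+\alpha\sigma\|=o(\sqrt n)$. Since
\begin{equation}\label{eq:sum}
M_++M_-=2(1-t^2)I+2t^2D ,
\end{equation}
Lemma \ref{lem:spec} gives $M_+\preceq2(I+t^2D)+o(1)I$. Let $Z=Z_0\cup Z_1$, and let $x_Z$ be the restriction of $x$ to $Z$. Then
\begin{align*}
(x-x_Z)^\top M_+(x-x_Z)&\le-\alpha n+2\alpha\sum_{i\in Z}|x_i|+2\sum_{i\in Z}(1+t^2\deg i)x_i^2+o(n)\\
&\le-\alpha(n-|Z|)+3\delta^3n+C\Xi\tau^2|Z_1|+o(n).
\end{align*}
For small $c_1$ this is at most $-\alpha n/4$. Take $v=(x-x_Z)/\tau$, and note that $\alpha/\tau^2\ge c\rho$.
\end{proof}

We round a feasible matrix $X$ of \eqref{eq:sdp} as follows. Extend it by zeros to $[n]$, raise its diagonal entries to $1$, and let $\hat\sigma$ be the signs of a Gaussian vector with this covariance. The arcsine formula and the Schur product theorem give
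\begin{equation}\label{eq:round}
\E\ip{\hat\sigma,\sigma}^2\ge\tfrac2\pi\,\sigma^\top X\sigma .
\end{equation}
We describe the algorithms with exact solutions of \eqref{eq:sdp}. A duality gap of $n^{-10}$ adds only $o(1)$ to the inequalities below.\\

\noindent{\bf Edge corruptions.} Changing one edge changes $\ip{M_+,X}$ by at most $2t+2t^2\le4/\sqrt d$, for every feasible $X$. With budget $c_1\rho\sqrt d\,n/16$, the total change is at most $c_1\rho n/4$. By Lemmas \ref{lem:spec} and \ref{lem:vector}, whp $\val(M_+(G'))$ is at most $c_1\rho n/4+o(n)$ under $P_0$, and at least $3c_1\rho n/4$ under $P_\theta$. This solves testing. Under $P_\theta$ an optimizer $X$ satisfies $\ip{M_+(G),X}\le-c_1\rho n/2$. Lemma \ref{lem:spec} then gives $\sigma^\top X\sigma\ge c\rho n^2/\alpha\ge c\delta n^2/\Lambda$, and \eqref{eq:round} solves weak recovery.\\

\noindent{\bf Vertex corruptions.} Let the budget be $\beta n$, where $\beta=c_2\rho/\Xi$ and $c_2$ is small compared with $c_1$. The constants $C$ below do not depend on $c_2$. Start with $S=[n]$, and perform at most $r=\lceil24\beta n\rceil$ rounds. In each round put $F=G'[S]$.
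\begin{enumerate}
\item If $F$ has a vertex of degree greater than $2K$, delete that vertex and a uniformly random neighbor from $S$.
\item Otherwise, compute primal and dual optimizers $X_\pm$, $y^\pm$ for $M_\pm(F)$, and put $y=y^++y^-$. If $\sum_iy_i\le c_1\rho n/2$, stop and answer $P_0$. If not, delete one vertex, chosen with probability proportional to $y_i$.
\end{enumerate}
If the procedure has not stopped after $r$ rounds, answer $P_\theta$. For recovery, choose one of the $r$ rounds uniformly and round its matrix $X_+$, using the zero matrix if none was computed.

Let $B$ consist of the corrupted vertices and the vertices of degree greater than $K$ in $G$. By \eqref{eq:degrees}, $|B|\le2\beta n$. A round of the first kind deletes a vertex of $B$ with probability at least $1/2$, because a vertex outside $B$ has at most $K$ neighbors outside $B$.

Consider a round of the second kind, and put $S'=S\setminus B$. The complement of $S'$ has size at most $51\beta n$. On $S'\times S'$, the matrices $M_\pm(F)$ and $M_\pm(G)$ differ only through the degrees. By \eqref{eq:degrees},
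\begin{equation}\label{eq:diagerr}
t^2\sum_{i\in S'}|\deg_Fi-\deg_Gi|\le t^2\big(2K|B|+51K\beta n+\delta^3dn\big)\le Cc_2\rho n .
\end{equation}
Under $P_\theta$, apply Lemma \ref{lem:vector} with $Z_1=[n]\setminus S'$. It gives $\val(M_+(F))>c_1\rho n/2$, so whp the procedure never answers $P_0$.

Write $X^Q$ for the restriction of $X$ to $Q\times Q$, and $y(Q)=\sum_{i\in Q\cap S}y_i$. Complementary slackness says that $E=M_+(F)+\diag(y^+)$ satisfies $EX_+=0$, and that $(X_+)_{ii}=1$ whenever $y_i^+>0$. If a vector in the kernel of $E$ is split into two parts, the two parts have the same $E$-quadratic form. Hence
\[
\ip{M_+(F),X_+^{S'}}+y^+(S')=\ip{M_+(F),X_+^B}+y^+(B).
\]
By \eqref{eq:sum} and dual feasibility of $y^-$, we have $M_+(F)\preceq C\Xi I+\diag(y^-)$. Thus $\ip{M_+(F),X_+^B}\le Cc_2\rho n+y^-(B)$. Add the corresponding inequalities with the signs exchanged, and use \eqref{eq:diagerr}:
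\[
\ip{M_+(G),X_+^{S'}}+\ip{M_-(G),X_-^{S'}}\le3y(B)-y(S)+Cc_2\rho n .
\]
Call the round \emph{clean} if $y(S)>c_1\rho n/2$ and $y(B)\le y(S)/6$. In a clean round the right side is at most $-c_1\rho n/5$. Any other round either stops or deletes a vertex of $B$ with probability at least $1/6$.

Under $P_0$, Lemma \ref{lem:spec} rules out clean rounds. Since $r/6\ge4\beta n\ge2|B|$, the procedure stops whp. This solves testing.

Under $P_\theta$, the expected number of rounds that are not clean is at most $6|B|\le r/2$. In a clean round, Lemma \ref{lem:spec} gives $\sigma^\top X_+^{S'}\sigma\ge c\delta n^2/\Lambda$. Restoring the coordinates in $B$ changes the square root of this quantity by at most $|B|\le2c_2\rho n$. So $\sigma^\top X_+\sigma\ge c\delta n^2/\Lambda$ as well, and \eqref{eq:round} solves weak recovery. This proves Theorem \ref{thm:alg}. \qed

\end{document}
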